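\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Von Neumann algebras of $\SL(3,\Z)$ and $\SL(5,\Z)$]{The von Neumann algebras of $\SL(3,\Z)$ and $\SL(5,\Z)$ are not isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

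\begin{document}
\begin{abstract}
We prove that for $n\geq5$ the von Neumann algebra of $\PSL(n,\Z)$ does not embed in that of $\SL(3,\Z)$. More generally, let $\Lambda$ be a lattice in $\SL(n,\R)$ and $\Gamma$ a discrete subgroup of $\SL(3,\C)$. Then every homomorphism from $\Lambda$ to the unitary group of a tracial crossed product by $\Gamma$ has uniformly convergent Fourier expansions in $L^2$.

The proof adds two ingredients to Lafforgue's method for strong property (T). One is a polynomial bound for Fourier multipliers on the noncommutative $L^4$ space of $\Gamma$. The other is an automatic bound on the growth of such homomorphisms.
\end{abstract}
\maketitle

\section{Introduction}

Lafforgue's proof of strong property (T) for $\SL(3,\R)$ \cite{L08} rests on the regularity of the operators that average over circles on the $2$-sphere. These operators belong to the Schatten class $S^p$ for $p>4$. As de la Salle points out in \cite{S13}, this accounts both for the class of Banach spaces for which he obtains strong Banach property (T), and for the range of exponents in which the noncommutative $L^p$ spaces of $\SL(3,\Z)$ are known to lack the completely bounded approximation property \cite{LS}. In the first problem the restriction has since been removed: nontrivial type is enough \cite{Yao}. The purpose of this paper is to show that for operator algebras the exponent $4$ is significant. It distinguishes the von Neumann algebra of $\SL(3,\Z)$ from those of lattices of larger rank.

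\subsection{Von Neumann algebras of higher rank lattices}
Denote by $L\Gamma$ the von Neumann algebra of a discrete group $\Gamma$. Connes conjectured that a group with property (T) and infinite conjugacy classes is determined by $L\Gamma$, see \cite{Connes}. In this generality the conjecture fails \cite{Zhou}. Its best known test case is whether the factors $L\PSL(n,\Z)$, $n\geq3$, depend on $n$. Cowling and Haagerup \cite{CH} settled the analogous question for lattices in the rank one groups $\mathrm{Sp}(n,1)$. In higher rank, Boutonnet and Houdayer recover the rank from the inclusion of $L\Gamma$ in the crossed product of the boundary action, see \cite{Hou}. To our knowledge, no two of the factors $L\PSL(n,\Z)$, $n\geq 3$, were known to be non-isomorphic.

For a trace preserving action of $\Gamma$ on a tracial von Neumann algebra $N$, write $x=\sum_\gamma\lambda_\gamma\widehat x(\gamma)$, with $\widehat x(\gamma)\in N$, for the Fourier expansion of $x\in N\rtimes\Gamma$. Our main result is the following.

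\begin{thm}\label{main}
Let $\Gamma$ be a discrete subgroup of $\SL(3,\C)$, and $\Lambda$ a lattice in $\SL(n,\R)$ with $n\geq5$. Let $u$ be a homomorphism from $\Lambda$ to the unitary group of a tracial crossed product $N\rtimes\Gamma$. For every $\varepsilon>0$ there is a finite set $E\subset\Gamma$ such that
\[\sum_{\gamma\notin E}\|\widehat{u_s}(\gamma)\|_2^2\leq\varepsilon\qquad\text{for all }s\in\Lambda.\]
\end{thm}

\begin{corollary}\label{cor1}
For $\Gamma$ and $\Lambda$ as above and $k\geq1$, every normal $*$-homomorphism $L\Lambda\to M_k(L\Gamma)$ is zero. In particular, for $n\geq5$ the factor $L\PSL(n,\Z)$ is not isomorphic to $L\SL(3,\Z)$, and embeds in none of its amplifications.
\end{corollary}

\begin{corollary}\label{cor2}
For $n\geq5$ and any probability measure preserving actions, the algebras $L^\infty(X)\rtimes\SL(3,\Z)$ and $L^\infty(Y)\rtimes\SL(n,\Z)$ are not isomorphic.
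\end{corollary}

We do not treat $n=4$, and we do not distinguish between two values of $n\geq5$.

\subsection{Fourier multipliers}
The idea of separating these factors by approximation properties of $L^p(L\Gamma)$ comes from \cite{LS} and from de Laat and de la Salle \cite{dLS}; see also \cite{S22,S26}. By \cite{dLS}, Corollary \ref{cor1} for $\SL(3,\Z)$ would follow if $L^4(L\SL(3,\Z))$ had the completely bounded approximation property. Lai and Liu \cite{LL} recently proved that $\SL(3,\Z)$ has the corresponding property for Schur multipliers on $S^4$. That property is not known to be an invariant of the von Neumann algebra, and they leave open the question for Fourier multipliers. We do not settle it either. What we prove is an estimate with a polynomial loss. Put
\[B(R)=\{\gamma\in\Gamma:\ \|\gamma\|\leq e^R,\ \|\gamma^{-1}\|\leq e^R\},\]
and write $Fa$ for the element obtained by multiplying the Fourier coefficients of $a$ by a function $F$.

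\begin{thm}\label{mult}
Let $\Gamma$ be a discrete subgroup of $\SL(3,\C)$. For every $R\geq1$ there is a finitely supported function $F_R\colon\Gamma\to[0,1]$, equal to $1$ on $B(R)$, such that
\[\|F_Ra\|_4\leq CR^4\|a\|_4\]
for every tracial von Neumann algebra $\cQ$ and every $a\in\cQ\mathbin{\overline\otimes}L\Gamma$. The constant $C$ is absolute.
\end{thm}

The proof works with triangles of ellipsoids in $\C^3$. Its geometric model is the retraction of a triangle onto a flat equilateral one, used by Ramagge, Robertson and Steger \cite{RRS} and by Lafforgue \cite{L00} to prove property (RD). The auxiliary matrices that we call lifts are analogues of those in the Haagerup--Buchholz inequality for free groups \cite{Buch}.

\medskip
Let us describe why a polynomial loss is affordable. Theorem \ref{mult} makes $s\mapsto\langle F_Ru_s,u_s\rangle$ a Schur multiplier of $S^4(\ell^2\Lambda)$, of norm $O(R^4)$. After induction to $\SL(n,\R)$, the argument of \cite{dLS} shows that this function converges exponentially fast along a suitable sequence. So it is already close to its limit at distance $C\log R$ from the identity. It remains to see that it is still close to $1$ at that distance. The triangle inequality does not give this, since the Fourier coefficients of the generators of $u(\Lambda)$ may have arbitrarily heavy tails.

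We obtain it by running Lafforgue's method a second time. If the elements with Fourier support in $B(R)$ formed a subalgebra, the squared norm of the projection of $u_s$ onto it would be a positive definite function of $s$. This is the usual way in which property (T) enters von Neumann algebras, see \cite{Popa}. They do not form a subalgebra, but a pigeonhole argument finds values of $R$ for which they behave like one on a given finite configuration. It turns out that each of Lafforgue's jumps can be controlled by a finite configuration whose size does not depend on the length of the jump. As a result, distance $t$ can be reached with $\log R$ polynomial in $\log t$.

\subsection{Organization of the paper}
Section \ref{prelim} collects elementary facts on kernels, positive matrices and induction. Theorem \ref{mult} is proved in \S\ref{secmult}. Theorem \ref{main} and its corollaries are proved in \S\ref{secrigid}.

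\section{Notation and Preliminaries}\label{prelim}

For numbers or Hermitian matrices, $A\lesssim B$ means $A\leq CB$ with an absolute constant $C$, and $A\asymp B$ means $A\lesssim B\lesssim A$. In \S\ref{secmult} a few large absolute constants are chosen one after the other, and later implicit constants may depend on earlier choices.

\subsection{Kernels}
We identify $a=\sum a_\gamma\otimes\lambda_\gamma\in\cQ\mathbin{\overline\otimes}L\Gamma$ with the kernel $a(x,y)=a_{x^{-1}y}$ on $\Gamma\times\Gamma$. This respects products, adjoints and operator norms. Likewise a finite $I\times J$ matrix $b$ over $\cQ\mathbin{\overline\otimes}L\Gamma$ is a $\Gamma$-invariant kernel with rows $r\in\Gamma\times I$ and columns $c\in\Gamma\times J$. Matrices carry the unnormalized trace. Thus
\[\|b\|_2^2=\sum_{r\in\{e\}\times I}\sum_c\|b(r,c)\|_2^2,\qquad\|b\|_4^2=\|bb^*\|_2,\qquad\|b_1b_2^*\|_2\leq\|b_1\|_4\|b_2\|_4.\]
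By interpolation, a linear map of norm $O(1)$ on $L^2$ and on $L^\infty$ has norm $O(1)$ on $L^4$.

\begin{lemma}\label{schur}
Let $\xi(r)\in\R^{18}$ have norm $O(1)$, and let $f_c$ be functions on $\R^{18}$ whose derivatives of order at most $20$ are $O(1)$. Then entrywise multiplication by $f_c(\xi(r))$ has norm $O(1)$ on operator valued matrices, for the operator norm.
\end{lemma}
\begin{proof}
Multiply $f_c$ by a fixed cutoff and expand it in a Fourier series. The $\nu$-th coefficient is $O((1+|\nu|)^{-20})$ uniformly in $c$. Each term is a function of $r$ times a function of $c$.
\end{proof}

\subsection{Positive matrices}
Let $\cP$ be the set of positive definite Hermitian $3\times3$ matrices, with the transitive action $g\cdot A=gAg^*$ of $\mathrm{GL}(3,\C)$. The distance from $A$ to $B$ is the least $t$ such that $e^{-t}A\leq B\leq e^tA$. It is invariant and proper. We write $A:B=(A^{-1}+B^{-1})^{-1}$. By simultaneous diagonalization,
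\begin{equation}\label{det}
A\lesssim B\ \text{ and }\ \det A\gtrsim\det B\quad\Longrightarrow\quad A\asymp B.
\end{equation}
Each $H\in\cP$ defines a Hilbert norm $|q|_H=(q^*H^{-1}q)^{1/2}$ on $\C^3$. Two vectors $q,q'$ are \emph{transverse for $H$} if, in this norm, both have length $\asymp1$ and the distance from $q'$ to $\C q$ is $\gtrsim1$.

Fix a maximal $1$-separated set $\cZ\subset\cP$. A ball of radius $O(1)$ contains $O(1)$ points of $\cZ$. A \emph{system of cutoffs} is a family $(f_Z)_{Z\in\cZ}$ of smooth functions on $\cP$ with two properties: $f_Z$ is supported within distance $O(1)$ of $Z$, and its derivatives of order at most $20$ are $O(1)$ in the chart $A\mapsto Z^{-1/2}\cdot A$. Fix a system $(\rho_Z)$ that is a partition of unity and has uniform bounds on the derivatives of each order.

Let $\Delta(A,B)=\tr(A^{-1}B)+\tr(B^{-1}A)$. Fix a smooth function $\omega$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a constant $T\geq1$ put $\kappa_T(A,B)=\omega(\Delta(A,B)/T)$. This function is invariant under $\mathrm{GL}(3,\C)$ and under inversion of both variables. There are systems of cutoffs $f^\nu,h^\nu$ and scalars $c_\nu$ such that
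\begin{equation}\label{expand}
\kappa_T(A,B)=\sum_\nu c_\nu\sum_{Z\in\cZ}f^\nu_Z(A)\overline{h^\nu_Z(B)},\qquad\sum_\nu|c_\nu|\lesssim1,
\end{equation}
with all constants depending only on $T$. To see this, expand $\rho_Z(A)\kappa_T(A,B)$ in a Fourier series in $B$, in the chart at $Z$, and multiply by a cutoff in $B$. The coefficients and their derivatives in $A$ decay rapidly.

The next lemma locates the moment at which two growing ellipsoids separate.

\begin{lemma}\label{stop}
Let $|q|_H\asymp|q'|_H\asymp1$, and let $A_m\asymp H+e^mqq^*$ and $A_m'\asymp H+e^mq'q'^*$ for $0\leq m\leq m_0$. Put
\[W_m=\kappa_T(A_m,A'_m)-\kappa_T(A_{m+1},A'_{m+1}),\]
where the second term is omitted if $m=m_0$. If the constant $T$ is large enough, then $\sum_mW_m=1$. Moreover $W_m\neq0$ implies that $A_m\asymp A'_m$ and, unless $m=m_0$, that $e^{m/2}q$ and $e^{m/2}q'$ are transverse for $A_m$.
\end{lemma}
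\begin{proof}
We may assume $H=1$. If $t$ is the distance from $q'$ to $\C q$, then $\Delta(A_m,A'_m)\asymp1+e^mt^2$. Hence $\sum W_m=\kappa_T(A_0,A_0')=1$ for large $T$. If $W_m\neq0$, then $\Delta(A_m,A_m')\lesssim T$, so $A_m\asymp A'_m$ and both vectors have length $\asymp1$ for $A_m$. If in addition $m<m_0$, then $\Delta(A_m,A_m')\gtrsim T$, so that $e^mt^2\gtrsim1$ for large $T$. This is the squared distance from $e^{m/2}q'$ to $\C q$ for $1+e^mqq^*$.
\end{proof}

\subsection{Induction}\label{induction}
Let $G=\SL(n,\R)$, $K=\SO(n)$, and let $\Lambda\subset G$ be a torsion-free lattice. It acts freely and properly on $G/K$, so there is a Borel map $\sigma\colon G\to\Lambda$ with $\sigma(shk)=s\sigma(h)$ for $s\in\Lambda$, $k\in K$. For a bounded function $\psi$ on $\Lambda$ define $\widetilde\psi$ on $G$ by
\begin{equation}\label{ind}
\widetilde\psi(g^{-1}g')=\int_{\Lambda\backslash G}\psi\big(\sigma(hg)^{-1}\sigma(hg')\big)\,dh,
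\end{equation}
where $dh$ is the invariant probability measure. This function is $K$-biinvariant. With $\Omega=\sigma^{-1}(e)$ we have $\widetilde\psi(g)=\sum_s\psi(s)\,|\Omega\cap s\Omega g^{-1}|$. The weights are continuous in $g$ and have sum $1$, so $\widetilde\psi$ is continuous.

Suppose that $\psi(s)=\langle\pi(s)\xi,\eta\rangle$ for a unitary representation $\pi$ of $\Lambda$. Then $\widetilde\psi$ is the coefficient of the induced representation at the vectors $h\mapsto\pi(\sigma(h))\xi$ and $h\mapsto\pi(\sigma(h))\eta$. By the Howe--Moore theorem \cite{HM}, a unitary representation of $G$ converges weakly at infinity to the projection on its invariant vectors. Therefore
\begin{equation}\label{HM}
\lim_{g\to\infty}\widetilde\psi(g)=\langle\xi_0,\eta\rangle,
\end{equation}
where $\xi_0$ is the projection of $\xi$ on the $\Lambda$-invariant vectors.

\section{Proof of Theorem \ref{mult}}\label{secmult}

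\subsection{Reduction to a shell}
Let $\chi\geq0$ be smooth, supported in $(-1,1)$, with $\sum_{m\in\Z}\chi(t-m)=1$. Define $F_R$ as the sum, over the integers $0\leq m,m'\leq2R+4$, of the functions
\[F(\gamma)=\chi\big(\log\tr(\gamma\gamma^*)-m\big)\,\chi\big(\log\tr((\gamma\gamma^*)^{-1})-m'\big).\]
It is finitely supported, takes values in $[0,1]$ and equals $1$ on $B(R)$.

Fix one of these $O(R^2)$ terms $F$. Call $(x,y)\in\Gamma^2$ \emph{admissible} if $F(x^{-1}y)\neq0$. To a row index $x$ and a column index $y$ we attach
\[X=e^{m'-m}xx^*,\qquad Y=yy^*.\]
Put $\alpha=\max(0,2m'-m)$, $\beta=\max(0,2m-m')$ and $L=1+\alpha+\beta\lesssim R$. Since $\det x=\det y=1$, an admissible pair can be moved by $\mathrm{GL}(3,\C)$ to the position
\[Y=1,\qquad X\asymp\diag(e^\alpha,1,e^{-\beta}).\]
We refer to this as \emph{adapted coordinates}. Theorem \ref{mult} follows from the next estimate.

\begin{prop}\label{shell}
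$\|Fa\|_4\lesssim L^{3/2}\|a\|_4$.
\end{prop}

A \emph{position} is a pair of integers $v=(i,j)$ with $0\leq i\leq\alpha$ and $0\leq j\leq\beta$. Positions are ordered coordinatewise. For all $x,y$ put
\[P_v(x,y)=(Y+e^{i-\alpha}X):(e^{\beta-j}X),\qquad Q_v(x,y)=(X+e^{-j}Y):(e^iY).\]
Both are $\Gamma$-equivariant in $(x,y)$. For an admissible pair, in adapted coordinates,
\begin{equation}\label{hull}
P_v(x,y)\asymp Q_v(x,y)\asymp\diag(e^i,1,e^{-j}).
\end{equation}
So these points fill a parallelogram going from $Y$ to $X$. We need two formulas for them because $P_v$ will be differentiated in $X$, and $Q_v$ in $Y$.

\subsection{Lifts}
We enlarge the rows and columns of $Fa$ so that they record some points of this parallelogram.

\begin{dfn}
Let $v\leq w$ be positions. A \emph{lift of type $(v,w)$} is a kernel $b(r,c)=\vartheta(r,c)a(x,y)$ with rows $r=(x,Z_1,\dots,Z_k)\in\Gamma\times\cZ^k$ and columns $c=(y,Z'_1,\dots,Z'_l)\in\Gamma\times\cZ^l$, where $1\leq k,l\leq3$ and
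\[\vartheta(r,c)=F(x^{-1}y)\prod_{p=1}^kf^p_{Z_p}\big(x^{-1}\cdot Q_{w_p}(x,y)\big)\prod_{p=1}^lh^p_{Z'_p}\big(y^{-1}\cdot P_{v_p}(x,y)\big).\]
Here $f^p,h^p$ are systems of cutoffs, and the positions satisfy
\[w_p\geq w,\quad w_k=w,\qquad v_p\leq v+(1,1),\quad v_l\geq v.\]
We call the factors \emph{row cutoffs at $w_p$} and \emph{column cutoffs at $v_p$}.
\end{dfn}

A lift is $\Gamma$-invariant. Only finitely many labels $Z_p,Z_p'$ occur in its nonzero entries, so it is a finite matrix over $\cQ\mathbin{\overline\otimes}L\Gamma$. If $\vartheta(r,c)\neq0$, then
\begin{equation}\label{centres}
x\cdot Z_k\asymp Q_w(x,y),\qquad y\cdot Z'_l\asymp P_v(x,y).
\end{equation}

\begin{lemma}\label{saturated}
A lift $b$ of type $(v,v)$ satisfies $\|b\|_4\lesssim\|a\|_4$.
\end{lemma}
\begin{proof}
Each pair $(x,y)$ gives $O(1)$ nonzero values of $\vartheta$, so $\|b\|_2\lesssim\|a\|_2$. By interpolation it suffices to prove $\|b\|_\infty\lesssim\|a\|_\infty$.

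Group the rows according to a point of $\cZ$ nearest to $x\cdot Z_k$, and the columns according to a point nearest to $y\cdot Z'_l$. By \eqref{centres}, each group of rows interacts with $O(1)$ groups of columns, and conversely. So it is enough to bound one block. In this block, discard the rows and columns on which $\vartheta$ vanishes. There is $H\in\cP$ such that $H\asymp P_v(x,y)$ whenever $\vartheta(r,c)\neq0$ in the block. For such an entry and a position $t=(t_1,t_2)$, \eqref{hull} gives
\begin{align*}
Q_t(x,y)&\asymp(H+e^{t_1-\alpha}X):(e^{\beta-t_2}X)&&\text{if }t\geq v,\\
P_t(x,y)&\asymp(H+e^{-t_2}Y):(e^{t_1}Y)&&\text{if }t\leq v+(1,1).
\end{align*}
Hence each $x$ occurs in $O(1)$ rows of the block, and each $y$ in $O(1)$ columns. The matrix $(a(x,y))_{r,c}$ therefore has norm $\lesssim\|a\|_\infty$. It remains to show that entrywise multiplication by $\vartheta$ has norm $O(1)$ on the block.

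Write $v=(i,j)$ and move $H$ to $1$. The pairs of Hermitian matrices
\[\xi(r)=(X^+,X^-)=(e^{i-\alpha}X,\,e^{j-\beta}X^{-1}),\qquad\zeta(c)=(Y^+,Y^-)=(e^{-j}Y,\,e^{-i}Y^{-1})\]
have norm $O(1)$ in $\R^{18}$. The factor $F(x^{-1}y)$ is a function of $\tr(Y^-X^+)$ and $\tr(X^-Y^+)$ with uniformly bounded derivatives. So Lemma \ref{schur} applies to it.

Consider a column cutoff at $t\leq v+(1,1)$, and fix $c$. We have
\begin{equation}\label{smoothP}
P_t(x,y)^{-1}=(Y+e^{t_1-i}X^+)^{-1}+e^{t_2-j}X^-.
\end{equation}
Let $E_c=\{\xi(r):\vartheta(r,c)\neq0\}$. At a point of $E_c$, adapted coordinates show that
\[e^{t_1-i}H\lesssim Y+e^{t_1-i}X^+,\qquad e^{t_2-j}H^{-1}\lesssim P_t(x,y)^{-1}.\]
Now regard $X^+$ and $X^-$ in \eqref{smoothP} as independent variables. By these two inequalities, a perturbation of $\xi$ of size $\epsilon$ changes both sums by a relative amount $O(\epsilon)$. Bounds on relative derivatives, that is on $A^{-1/2}(\partial^\nu A)A^{-1/2}$, are preserved by sums and inverses of positive matrices. So for a small absolute $\epsilon$, the cutoff is a function of $\xi$ with $O(1)$ derivatives of order at most $20$ on the $\epsilon$-neighbourhood of $E_c$.

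Multiply it by a function of $\xi$ with $O(1)$ derivatives, supported in this neighbourhood and equal to $1$ on $E_c$. This does not change $\vartheta$, and Lemma \ref{schur} applies to the modified factor.

A row cutoff at $t\geq v$ is treated in the same way, with $r$ fixed and $\zeta$ as the variable. The formula is
\[Q_t(x,y)^{-1}=(X+e^{j-t_2}Y^+)^{-1}+e^{i-t_1}Y^-,\]
and the two inequalities are $e^{j-t_2}H\lesssim X+e^{j-t_2}Y^+$ and $e^{i-t_1}H^{-1}\lesssim Q_t(x,y)^{-1}$.
\end{proof}

The following lemma is the mechanism that adds cutoffs. Call an \emph{elementary weight} a function of $(x,y,x')$ of the form $\kappa_T(P_t(x,y),P_t(x',y))$, or a difference of two such functions at neighbouring positions.

\begin{lemma}\label{refine}
Let $b=\vartheta a$ be $Fa$ or a lift. Let $W$ be a product of at most two elementary weights, $S$ a $\Gamma$-invariant set of pairs of rows, and $w,w'$ two positions. Assume the following for each $(r,r')\in S$. As $c$ runs over the columns with $W(x,y,x')\vartheta(r,c)\vartheta(r',c)\neq0$, each of $Q_w(x,y)$ and $Q_{w'}(x',y)$ stays in a set of diameter $O(1)$. Then the kernel
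\[1_S(r,r')\sum_cW(x,y,x')\,b(r,c)\,b(r',c)^*\]
has $L^2$ norm $\lesssim\sup\|b_1\|_4\|b_2\|_4$. Here $b_1$ and $b_2$ are obtained from $b$ by adding a row cutoff, at $w$ and $w'$ respectively, and for each factor of $W$ a column cutoff at a position occurring in that factor.
\end{lemma}
\begin{proof}
Insert
\[1=\sum_{Z,Z'}\rho_Z\big(x^{-1}\cdot Q_w(x,y)\big)\,\rho_{Z'}\big(x'^{-1}\cdot Q_{w'}(x',y)\big)\]
in the sum over $c$. For $(r,r')\in S$ only $O(1)$ pairs $(Z,Z')$ contribute. By the Cauchy--Schwarz inequality, the $L^2$ norm is at most a constant times that of the kernel with rows $(r,Z)$ and columns $(r',Z')$ whose entries are the individual contributions. Removing $1_S$ from this kernel can only increase its $L^2$ norm.

Next write $W$ as a signed sum of at most four products of functions $\kappa_T$. Apply \eqref{expand} to each of these at the points $y^{-1}\cdot P_t(x,y)$ and $y^{-1}\cdot P_t(x',y)$. The kernel becomes a combination of products $b_1b_2^*$, with coefficients of total absolute value $O(1)$. H\"older's inequality concludes.
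\end{proof}

\subsection{Two reductions}
We first treat lifts whose two positions differ in only one coordinate.

\begin{lemma}\label{half}
Let $v=(i,j)$, and let $w=(\alpha,j)$ or $w=(i,\beta)$. A lift $b$ of type $(v,w)$, with one row cutoff and two column cutoffs, satisfies $\|b\|_4^2\lesssim L\|a\|_4^2$.
\end{lemma}
\begin{proof}
Let $w=(\alpha,j)$, and suppose $\vartheta(r,c)\vartheta(r',c)\neq0$. By \eqref{centres}, $H=P_v(x,y)$ satisfies $H\asymp P_v(x',y)$. By \eqref{hull}, the matrices
\[A_m=P_{(i+m,j)}(x,y),\qquad A'_m=P_{(i+m,j)}(x',y)\qquad(0\leq m\leq\alpha-i)\]
satisfy the hypothesis of Lemma \ref{stop}. The resulting weights $W_m$ split $bb^*$ into at most $L$ kernels.

Assume also that $W_m\neq0$, and move $A_m$ to $1$. If $m<\alpha-i$, there are transverse unit vectors $q,q'$ such that
\[Q_w(x,y)\asymp1+e^{\alpha-i-m}qq^*,\qquad Q_w(x',y)\asymp1+e^{\alpha-i-m}q'q'^*.\]
The inverses of these matrices are $\lesssim1$. Up to a constant they dominate the orthogonal projections on $q^\perp$ and $q'^\perp$, whose sum is $\gtrsim1$. Hence
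\[Q_w(x,y):Q_w(x',y)\asymp A_m\asymp A'_m.\]
This also holds, trivially, if $m=\alpha-i$. By \eqref{centres} the left-hand side is determined by $(r,r')$ up to distance $O(1)$.

So Lemma \ref{refine} applies to all pairs of rows, with both new row cutoffs at $t=(i+m,j)$. It produces lifts of type $(t,t)$. By Lemma \ref{saturated}, each of the kernels has $L^2$ norm $\lesssim\|a\|_4^2$.

For $w=(i,\beta)$, apply the same argument to the inverses of $P_{(i,j+m)}$ and $Q_w$.
\end{proof}

The second reduction is where dimension $3$ is essential: two distinct points of a projective plane cannot both lie on two distinct lines.

\begin{proof}[Proof of Proposition \ref{shell}]
Let $(x,y)$ and $(x',y)$ be admissible. Apply Lemma \ref{stop} to the sequences $P_{(i,0)}(x,y)$ and $P_{(i,0)}(x',y)$, $0\leq i\leq\alpha$. This gives weights $W_i$. When $W_i\neq0$, the two matrices of index $i$ are comparable. So the lemma applies again, with a larger constant $T$, to $P_{(i,j)}(x,y)^{-1}$ and $P_{(i,j)}(x',y)^{-1}$, $0\leq j\leq\beta$. This gives weights $W'_{ij}$.

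The products $W_{ij}=W_iW'_{ij}$ have sum $1$, and they split $(Fa)(Fa)^*$ into at most $L^2$ kernels. We show that each has $L^2$ norm $\lesssim L\|a\|_4^2$, which proves the proposition.

Suppose $W_{ij}\neq0$. Put $H=P_{(i,j)}(x,y)\asymp P_{(i,j)}(x',y)$, $\mu=\alpha-i$ and $\nu=\beta-j$. In adapted coordinates for $(x,y)$, consider the vector $q=e^{i/2}e_1$ and the dual vector $\eta=e^{j/2}e_3$. Define $q',\eta'$ in the same way from $(x',y)$.

If $\nu>0$, then $\eta,\eta'$ are transverse for $H^{-1}$. If $\mu>0$, then $q,q'$ are transverse for $P_{(i,0)}(x,y)$. They are then also transverse for $H$, because their lengths for $H$ are $\asymp1$ and $H\lesssim P_{(i,0)}(x,y)$.

Now move $H$ to $1$. Both $X$ and $X'$ have eigenvalues comparable to $e^\mu,1,e^{-\nu}$. Moreover
\[X\gtrsim e^\mu qq^*,\qquad X^{-1}\gtrsim e^\nu\eta\eta^*,\qquad\eta^*q=0,\]
and the same holds with primes. We claim that
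\begin{equation}\label{dich}
\max\big(\tr(X^{-1}X'),\ \tr(X'^{-1}X)\big)\gtrsim e^{\mu+\nu}.
\end{equation}
Suppose $\mu,\nu>0$. Then $|\eta^*q'|+|\eta'^*q|\gtrsim1$. Otherwise $\eta$ and $\eta'$ would both be close to the line orthogonal to $q$ and $q'$, contrary to their transversality. This gives \eqref{dich}. If $\nu=0<\mu$, then $X\asymp1+e^\mu qq^*$, so $q'^*X^{-1}q'\gtrsim1$ and \eqref{dich} follows. The case $\mu=0<\nu$ is the same after taking inverses, and the case $\mu=\nu=0$ is trivial.

Let $S$ be the invariant set of pairs $(x,x')$ with $\tr(X^{-1}X')\geq\tr(X'^{-1}X)$, and suppose $(x,x')\in S$. We have $X+e^{-\mu}X'\lesssim X+1$. By \eqref{dich},
\[\det(X+e^{-\mu}X')\geq e^{-\mu}\tr(X^{-1}X')\det X\gtrsim e^\nu\det X\asymp\det(X+1).\]
In the same way $X'^{-1}+e^{-\nu}X^{-1}\lesssim X'^{-1}+1$, and
\[\det(X'^{-1}+e^{-\nu}X^{-1})\gtrsim e^\mu\det X'^{-1}\asymp\det(X'^{-1}+1).\]
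It follows from \eqref{det} and \eqref{hull} that
\[Q_{(\alpha,j)}(x,y)\asymp X+H\asymp X+e^{-\mu}X',\qquad Q_{(i,\beta)}(x',y)\asymp X':H\asymp X':(e^\nu X).\]
The right-hand sides do not involve $y$. So Lemma \ref{refine} applies on $S$ with $w=(\alpha,j)$ and $w'=(i,\beta)$. By symmetry it applies on the complement of $S$ with $w$ and $w'$ exchanged. The lifts it produces are those of Lemma \ref{half}, so $\|b_1\|_4\|b_2\|_4\lesssim L\|a\|_4^2$ as required.
\end{proof}

\section{Rigidity of lattices in $\SL(n,\R)$}\label{secrigid}

Throughout this section $\Gamma,\Lambda,u$ are as in Theorem \ref{main}, and $M=N\rtimes\Gamma$ has tracial state $\tau$. The conclusion of the theorem passes from a set of unitaries to its left translate by a fixed unitary, as one sees by approximating that unitary in $L^2$ by a finite Fourier sum. It therefore passes from a finite index subgroup to $\Lambda$. By Selberg's lemma we may assume that $\Lambda$ is torsion-free, and use the notation of \S\ref{induction}.

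\subsection{Statements}
Let $\cA_R$ be the space of elements of $M$ with Fourier support in $B(R)$. Then $\cA_R^*=\cA_R$ and $\cA_R\cA_{R'}\subset\cA_{R+R'}$. Its unit ball $\cC_R$ for the operator norm is convex and closed in $L^2(M)$. For a unitary $w\in M$ put
\[\Psi_R(w)=1-\dist_{L^2}(w,\cC_R)^2\in[0,1].\]
By Kaplansky's density theorem, $\Psi_R(w)$ increases to $1$ as $R\to\infty$. Define two functions on $\Lambda$ by
\[\psi_R(s)=\Psi_R(u_s),\qquad\theta_R(s)=\langle F_Ru_s,u_s\rangle=\sum_\gamma F_R(\gamma)\|\widehat{u_s}(\gamma)\|_2^2.\]
Since $\cC_R\subset\cA_R$, we have $\psi_R\leq\theta_R$. Finally let $t_j=(5/4)^j$ and
\[g_j=\diag(e^{t_j},e^{t_j},1,e^{-t_j},e^{-t_j})\in\SL(5,\R)\subset G.\]

\begin{prop}\label{two}
\begin{itemize}
\item[(a)] For all $R\geq1$ and $j\geq2$,
\[|\widetilde\theta_R(g_j)-\widetilde\theta_R(g_{j+1})|\lesssim R^4e^{-t_j/8}.\]
\item[(b)] For every $\varepsilon>0$ there is $C$ such that, with $R_j=\exp(Cj^{74})$,
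\[\widetilde\psi_{R_j}(g_j)\geq1-\varepsilon\qquad\text{for all large }j.\]
\end{itemize}
\end{prop}

We deduce the results of the introduction before proving this proposition.

\begin{proof}[Proof of Theorem \ref{main}]
Let $e_N$ be the orthogonal projection of $L^2(M)$ onto $L^2(N)$. The basic construction $\langle M,e_N\rangle$ has a semifinite trace with $\Tr(xe_Ny)=\tau(xy)$. It satisfies $\Tr(fxe_Nx^*)=\langle fx,x\rangle$ for $f\in\langle M,e_N\rangle$ and $x\in M$.

The multiplier $F_R$ acts on $L^2(M)$ as $f_R=\sum_\gamma F_R(\gamma)\lambda_\gamma e_N\lambda_\gamma^*$, a positive contraction of finite trace. So $\theta_R(s)=\Tr(f_Ru_se_Nu_s^*)$ is a coefficient of the conjugation representation of $\Lambda$ on $L^2(\langle M,e_N\rangle)$. Let $z$ be the projection of $e_N$ on the invariant vectors. It lies in the closed convex hull of the orbit of $e_N$, so $z\geq0$. By \eqref{HM} and Proposition \ref{two}, for large $j$,
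\[\Tr z\geq\Tr(f_{R_j}z)=\lim_i\widetilde\theta_{R_j}(g_i)\geq1-\varepsilon-O\big(R_j^4e^{-t_j/8}\big).\]
The error term tends to $0$, since $\log R_j$ is polynomial in $j$ and $t_j$ is exponential. Hence $\Tr z\geq1$.

Given $\varepsilon>0$, choose $t>0$ so that the spectral projection $q=1_{[t,\infty)}(z)$ satisfies $\Tr(qz)\geq1-\varepsilon^2$. It has finite trace and commutes with $u(\Lambda)$. Viewing $u_s$ as a vector of $L^2(M)$, we get
\[\|qu_s\|_2^2=\Tr(qu_se_Nu_s^*)=\Tr(qe_N)=\Tr(qz)\geq1-\varepsilon^2.\]
With $p_R=\sum_{\gamma\in B(R)}\lambda_\gamma e_N\lambda_\gamma^*$, this gives
\[\|(1-p_R)u_s\|_2\leq\varepsilon+\|(1-p_R)qu_s\|_2\leq\varepsilon+\Tr\big(q(1-p_R)q\big)^{1/2}.\]
The last term does not depend on $s$, and tends to $0$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\pi\colon L\Lambda\to M_k(L\Gamma)$ be a normal $*$-homomorphism and $p=\pi(1)$. Apply Theorem \ref{main} to $u_s=\pi(\lambda_s)+1-p$, with $\Gamma$ acting trivially on $N=M_k(\C)$. It shows that $\{\pi(\lambda_s)\}$ is relatively compact in $L^2$. But $\pi(\lambda_s)\to0$ weakly as $s\to\infty$, and $\|\pi(\lambda_s)\|_2=\|p\|_2$. So $p=0$. For the last assertion, a torsion-free finite index subgroup of $\SL(n,\Z)$ embeds in $\PSL(n,\Z)$.
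\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Otherwise $M=L^\infty(X)\rtimes\SL(3,\Z)$ contains the II$_1$ factor $L\Lambda$, where $\Lambda$ is torsion-free of finite index in $\SL(n,\Z)$. With $N=L^\infty(X)$, the proof above gives a nonzero projection of finite trace in $(L\Lambda)'\cap\langle M,e_N\rangle$. By Popa's intertwining theorem \cite[Theorem 2.1]{Popa}, the existence of such a projection implies that a nonzero corner of $L\Lambda$ embeds in a corner of $N$. This is impossible because $N$ is abelian.
\end{proof}

\subsection{Harmonic analysis on $(\SO(4),\SO(3))$}
Let $\mathbb S^3$ be the unit sphere of $\R^4$, with a base point $o$. For $t,t'\in[-1,1]$ let $\mathrm m_{t,t'}$ be the law of $\langle x,x'\rangle$, where $x,x'$ are independent and uniform on $\{\langle x,o\rangle=t\}$ and $\{\langle x',o\rangle=t'\}$ respectively. Part (i) below is the estimate used in \cite{dLS}. We include its short proof.

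\begin{lemma}\label{sphere}
Let $\varphi$ be continuous on $[-1,1]$, and $0\leq\delta\leq1/2$.
\begin{itemize}
\item[(i)] Suppose that $\big\|\big(\sqrt{\mu_i\mu_j}\,\varphi(\langle x_i,x_j\rangle)\big)_{i,j}\big\|_{S^{4/3}}\leq A$ for every finite family $x_i\in\mathbb S^3$ and every probability vector $(\mu_i)$. Then $|\varphi(0)-\varphi(\delta)|\lesssim A\delta^{1/4}$.
\item[(ii)] $\big|\int\varphi\,d(\mathrm m_{0,0}-2\mathrm m_{0,\delta}+\mathrm m_{\delta,\delta})\big|\lesssim\delta^{1/2}\|\varphi\|_\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
The spherical functions of $\mathbb S^3$ are $\phi_k(\cos t)=\sin(kt)/(k\sin t)$, $k\geq1$. The operator with kernel $\varphi(\langle x,y\rangle)$ has eigenvalues $c_k$ with multiplicities $k^2$, where $\varphi=\sum k^2c_k\phi_k$ in $L^2$. On $[-1/2,1/2]$ we have $|\phi_k|\lesssim1/k$ and $|\phi_k'|\lesssim1$. Therefore
\begin{equation}\label{four}
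\sum_kk^2|\phi_k(0)-\phi_k(\delta)|^4\lesssim\sum_kk^2\min(\delta,1/k)^4\lesssim\delta.
\end{equation}

In (i), approximating the kernel by step functions gives $\sum k^2|c_k|^{4/3}\leq A^{4/3}$. By H\"older's inequality the expansion of $\varphi$ converges uniformly on $[-1/2,1/2]$, and (i) follows from \eqref{four}.

In (ii) we may assume that $\varphi$ is a polynomial. The product formula $\int\phi_k\,d\mathrm m_{t,t'}=\phi_k(t)\phi_k(t')$ shows that the integral is $\sum k^2c_k(\phi_k(0)-\phi_k(\delta))^2$. Since $\sum k^2|c_k|^2\leq\|\varphi\|_\infty^2$, we conclude by \eqref{four} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Combinatorics of the jumps}
Let $\SO(4)\subset\SL(5,\R)$ act on the last four coordinates, and let $o$ be the second basis vector. For $x\in\mathbb S^3$ choose measurably $k_x\in\SO(4)$ with $k_xo=x$. A matrix $D=\diag(e^a,e^b,e^c,e^c,e^c)\in\SL(5,\R)$ commutes with the stabilizer $\SO(3)$ of $o$. So the $K$-double cosets of $Dk_x^{-1}k_yD$ and of $D^{-1}k_x^{-1}k_yD$ depend only on $\langle x,y\rangle$.

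Say that two elements of $G$ differ by a \emph{$\delta$-jump} if, for some such $D$ and in some order, their double cosets are those of $Dk_xD$ and $Dk_yD$ with $\langle x,o\rangle=0$ and $0\leq\langle y,o\rangle\leq\delta$. The following path is of the kind used in \cite{L08,dLS}.

\begin{lemma}\label{path}
One can go from $g_j$ to $g_{j+1}$ by eight $e^{-t_j/2}$-jumps.
\end{lemma}
\begin{proof}
We describe a double coset by the unordered logarithms of its singular values. Consider $(p,s,s',t,t)$ with $s\geq s'\geq t$, and take $2a=p$, $2b=s+s'-t$, $2c=t$. If $\langle y,o\rangle=\delta$, the singular values of $Dk_yD$ are $e^p,e^t,e^t$ and those of
\[\begin{pmatrix}\delta e^{2b}&-\sqrt{1-\delta^2}\,e^{b+c}\\ \sqrt{1-\delta^2}\,e^{b+c}&\delta e^{2c}\end{pmatrix}.\]
This matrix has determinant $e^{s+s'}$. Its norm is $e^{(s+s')/2}$ at $\delta=0$ and $e^{2b}\geq e^s$ at $\delta=1$. So the norm equals $e^s$ for some $\delta$, and the first entry shows that $\delta\leq e^{s-2b}=e^{t-s'}$.

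Thus one $e^{t-s'}$-jump replaces $s$ and $s'$ by their mean. Two $e^{-m}$-jumps replace $(s,s')$ by any pair with the same sum, provided all four numbers are at least $t+m$. Using $D^{-1}$ in place of $D$, the same is true if all four are at most $t-m$. In units of $t_j/4$, we now follow the path
\begin{multline*}
(4,4,0,-4,-4)\to(5,4,-1,-4,-4)\to(5,5,-2,-4,-4)\\
\to(5,5,-1,-4,-5)\to(5,5,0,-5,-5).
\end{multline*}
The first two moves use $t=-4$ and the last two use $t=5$. In each of them we can take $m=2$.
\end{proof}

\subsection{First step: exponential convergence}
We prove Proposition \ref{two}(a). The map $\lambda_\gamma x\mapsto\lambda_\gamma x\otimes\lambda_\gamma$, $x\in N$, is a trace preserving embedding of $M$ in $M\mathbin{\overline\otimes}L\Gamma$. By Theorem \ref{mult}, $F_R$ therefore has norm $\lesssim R^4$ on the $L^4$ space of every matrix algebra over $M$.

Let $s_i,s'_j\in\Lambda$ be finite families and $A$ a scalar matrix. Put $U=\diag(u_{s_i})$ and $V=\diag(u_{s'_j})$. Then
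\[\big(\theta_R(s_i^{-1}s_j')A_{ij}\big)_{i,j}=(\mathrm{id}\otimes\tau)\Big(U\,F_R\big(U^*(A\otimes1)V\big)\,V^*\Big).\]
So $(\theta_R(s_i^{-1}s_j'))$ is a Schur multiplier of norm $\lesssim R^4$ on $S^4$, and by duality on $S^{4/3}$. By \eqref{ind} the same holds for $(\widetilde\theta_R(h_i^{-1}h_j'))$, for any finite families $h_i,h_j'\in G$.

Take $h_i=k_{x_i}D^{-1}$ and $h_j'=k_{x_j}D$, and apply this multiplier to the rank one projection $(\sqrt{\mu_i\mu_j})$. We see that $\varphi(\langle x,y\rangle)=\widetilde\theta_R(Dk_x^{-1}k_yD)$ satisfies the hypothesis of Lemma \ref{sphere}(i) with a bound $\lesssim R^4$. So for $\delta\leq1/2$, a $\delta$-jump changes $\widetilde\theta_R$ by $O(R^4\delta^{1/4})$. Lemma \ref{path} gives (a).

\subsection{Second step: automatic control of the growth}
We prove Proposition \ref{two}(b). The next lemma says that $\Psi_R$ is almost positive definite on any finite family on which increasing $R$ gains little.

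\begin{lemma}\label{gram}
Let $w_1,\dots,w_m$ be unitaries in $M$, let $R\geq1$, and let $d\geq1$ be an integer. Put
\[\epsilon=\frac1d+\sum_{i,j}(\Psi_{3d^2R}-\Psi_R)(w_i^*w_j).\]
There are vectors $\eta_i$ in a real Hilbert space such that
\[|\Psi_R(w_i^*w_j)-\langle\eta_i,\eta_j\rangle|\lesssim m^3\epsilon^{1/4}\qquad\text{for all }i,j.\]
\end{lemma}
\begin{proof}
We may assume $\epsilon\leq1$. We use Jackson's theorem: a $1$-Lipschitz function on an interval of length $l$ is uniformly within $O(l/d)$ of a polynomial of degree at most $d$.

Let $w=w_i^*w_j$, and let $y=y_{ij}$ be its nearest point in $\cC_R$. We first show that
\begin{equation}\label{orth}
|\langle w-y,z\rangle|\lesssim\epsilon^{1/2}\qquad\text{for all }z\in\cC_{dR}.
\end{equation}
Put $x=y+\epsilon^{1/2}z\in\cA_{dR}$, so that $\|x\|\leq2$. Let $x=v|x|$ be its polar decomposition and $x_0=v\min(|x|,1)$. Then
\[\mathrm{Re}\langle w-x_0,x-x_0\rangle=\mathrm{Re}\,\tau\big((|x|-1)_+v^*w\big)-\tau\big((|x|-1)_+\big)\leq0,\]
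so $\|w-x_0\|_2\leq\|w-x\|_2$. Also $x_0=xh(x^*x)$, where $h(t)=\min(1,t^{-1/2})$ is Lipschitz. Replacing $h$ by a polynomial of degree at most $d$ and rescaling, we find an element of $\cC_{3d^2R}$ within $O(1/d)$ of $x_0$. Consequently
\[\|w-y\|_2^2-\epsilon\leq\dist_{L^2}(w,\cC_{3d^2R})^2\leq\|w-y-\epsilon^{1/2}z\|_2^2+O(1/d).\]
Expanding gives $\mathrm{Re}\langle w-y,z\rangle\lesssim\epsilon^{1/2}$. Multiplying $z$ by a phase gives \eqref{orth}.

By uniqueness of nearest points, $Y=(y_{ij})$ is self-adjoint, and $\|Y\|\leq m$. Write $Y=Y_+-Y_-$. The matrix $U=(w_i^*w_j)$ is positive, so
\[\|Y_-\|_2^2=-\langle Y,Y_-\rangle\leq\langle U-Y,Y_-\rangle.\]
In operator norm, $Y_-$ is within $O(m/d)$ of a polynomial in $Y$ of degree at most $d$. The entries of this polynomial belong to $\cA_{dR}$ and have norm $O(m)$. Applying \eqref{orth} to each entry, we get $\|Y_-\|_2^2\lesssim m^3\epsilon^{1/2}$.

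Let $c_i$ be the $i$-th column of $Y_+^{1/2}$, and put $\eta_i=c_ic_i^*$, a self-adjoint element of $L^2(M_m(M))$. Then
\[\langle\eta_i,\eta_j\rangle=\|(Y_+)_{ij}\|_2^2=\|y_{ij}\|_2^2+O(m^3\epsilon^{1/4}).\]
Finally $\Psi_R(w)=\|y\|_2^2+2\mathrm{Re}\langle w-y,y\rangle=\|y\|_2^2+O(\epsilon^{1/2})$, again by \eqref{orth}.
\end{proof}

We use this to cross one jump. It is essential that the increase of $R$ below does not depend on $D$.

\begin{lemma}\label{jump}
Suppose that $g,g'$ differ by a $\delta$-jump, with $\delta\leq1/2$. Let $R\geq1$, let $m\geq1$ be an integer, and put $d=m^{18}$ and $R'=(3d^2)^dR$. Then
\[\widetilde\psi_{R'}(g')\geq\widetilde\psi_R(g)-O\big(\delta^{1/4}+m^{-1/2}\big).\]
\end{lemma}
\begin{proof}
Let $D$ define the jump. Decreasing $\delta$, we may assume that the two inner products with $o$ are exactly $0$ and $\delta$. Choose $x_1,\dots,x_m$ uniformly on $\{\langle x,o\rangle=0\}$, choose $x_{m+1},\dots,x_{2m}$ uniformly on $\{\langle x,o\rangle=\delta\}$, and choose $h$ uniformly in $\Omega$, all independently. Put $a_i=1/m$ for $1\leq i\leq m$ and $a_i=-1/m$ for $m<i\leq2m$. Define random unitaries
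\[w_0=u_{\sigma(hD^{-1})},\qquad w_i=u_{\sigma(hk_{x_i}D)}\quad(1\leq i\leq2m).\]

As $\rho$ runs over the $d$ scales $(3d^2)^lR$, $0\leq l<d$, the nonnegative numbers
\[\mathbb E\sum_{i,j=0}^{2m}(\Psi_{3d^2\rho}-\Psi_\rho)(w_i^*w_j)\]
telescope, and their sum is at most $(2m+1)^2$. Fix a scale $\rho\in[R,R']$ for which this number is at most $(2m+1)^2/d$. Let $\mathcal E$ be the random error bound given by Lemma \ref{gram} for $w_0,\dots,w_{2m}$ at scale $\rho$. By Jensen's inequality,
\[\mathbb E\,\mathcal E\lesssim m^3(m^2/d)^{1/4}=1/m.\]

Put
\[I=\sum_{i\geq1}a_i\Psi_\rho(w_0^*w_i),\qquad J=\sum_{i,j\geq1}a_ia_j\Psi_\rho(w_i^*w_j).\]
The vectors of Lemma \ref{gram} satisfy $\|\eta_0\|^2\leq1+\mathcal E$ and $\|\sum a_i\eta_i\|^2\leq J+4\mathcal E$. By the Cauchy--Schwarz inequality,
\[|I|\leq(1+\mathcal E)^{1/2}(J+4\mathcal E)^{1/2}+2\mathcal E.\]
If $\mathcal E\leq1$, this gives $I^2\leq4J+24\mathcal E$. The same inequality holds if $\mathcal E>1$, because $|I|\leq1$ and $|J|\leq4$.

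We now take expectations. By \eqref{ind}, $|\mathbb EI|=|\widetilde\psi_\rho(g)-\widetilde\psi_\rho(g')|$. Let $\varphi$ be the continuous function with values in $[0,1]$ given by $\varphi(\langle x,y\rangle)=\widetilde\psi_\rho(D^{-1}k_x^{-1}k_yD)$. By \eqref{ind} again, $\mathbb EJ=\sum a_ia_j\mathbb E\varphi(\langle x_i,x_j\rangle)$. The terms with $i=j$ have total weight $2/m$. So Lemma \ref{sphere}(ii) gives $|\mathbb EJ|\lesssim\delta^{1/2}+1/m$. Altogether
\[|\widetilde\psi_\rho(g)-\widetilde\psi_\rho(g')|^2\leq\mathbb EI^2\lesssim\delta^{1/2}+1/m.\]
Since $\widetilde\psi_R\leq\widetilde\psi_\rho\leq\widetilde\psi_{R'}$, the lemma follows.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{two}(b)]
For $j\geq2$, apply Lemma \ref{jump} with $m=j^4$ to each of the eight jumps of Lemma \ref{path}. Then $d=j^{72}$ and $d\log(3d^2)\lesssim j^{73}$. So there is an absolute constant $C_0$ such that, for every $R\geq1$,
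\[\widetilde\psi_{R\exp(C_0j^{73})}(g_{j+1})\geq\widetilde\psi_R(g_j)-C_0j^{-2}.\]
Choose $j_0\geq2$ with $C_0\sum_{j\geq j_0}j^{-2}\leq\varepsilon/2$. By monotone convergence there is $R$ with $\widetilde\psi_R(g_{j_0})\geq1-\varepsilon/2$. Iterating the inequality, we get
\[\widetilde\psi_{R\exp(C_0j^{74})}(g_j)\geq1-\varepsilon\qquad\text{for all }j\geq j_0.\]
This proves (b) with $C=C_0+\log R$.
\end{proof}

\end{document}
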